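\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\pa}{par}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{oprob}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On the biautomaticity of two-dimensional CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Levitt and McCammond that every compact locally CAT(0) triangle-square complex has a biautomatic fundamental group. The proof applies to all groups acting geometrically and cellularly on two-dimensional CAT(0) Euclidean complexes whose angles are rational multiples of $\pi$. The assumption on the angles cannot be omitted: we construct a compact two-dimensional locally CAT(0) complex whose fundamental group is not even automatic. This gives a negative answer to a question from the list of Farb, Hruska and Thomas.
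\end{abstract}

\section{Introduction}

Automatic and biautomatic groups \cite{ECH} have normal forms that are recognized by a finite automaton and change little when their endpoints move. CAT(0) geodesics have the second property, but usually not the first. Question 43 of \cite{FHT} asks whether a group acting geometrically on a CAT(0) piecewise Euclidean $2$-complex is nevertheless biautomatic.

Positive answers are known for special shapes of cells. Gersten and Short \cite{GS} treated complexes modelled on one of the four Euclidean reflection tilings, in particular square complexes and triangle complexes. These two cases extend to CAT(0) cube complexes \cite{NR} and systolic complexes \cite{JS}. Related results cover spaces with isolated flats \cite{HK}, Coxeter groups \cite{OP} and their blowups \cite{KTP}, and $7$-located $5$-systolic complexes \cite{Oya}. On the negative side, Leary and Minasyan \cite{LMi} found CAT(0) groups of dimension three that are not biautomatic; see also \cite{HV}.

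The simplest case left open is that of complexes containing both unit squares and unit equilateral triangles. It is reported as settled in \cite{FHT}, but the later paper of Levitt and McCammond states it as a conjecture \cite[Conjecture 1.2]{LMc}. They proposed to prove it using Gersten--Short geodesics, subject to two conjectures about flats. Kandybo \cite{Kan} refuted both of these with two complexes $X_1$ and $X_2$, in whose universal covers the Gersten--Short geodesics do not fellow travel. He showed that $\pi_1(X_1)$ is biautomatic and left the case of $\pi_1(X_2)$ open.

We settle both the triangle-square conjecture and the general question.

\textbf{Main Theorem}
{\itshape
\begin{itemize}
\item[(A)] Let $G$ act geometrically and cellularly on a CAT(0) Euclidean polyhedral complex of dimension at most $2$, in which all angles of $2$-cells are rational multiples of $\pi$. Then $G$ is biautomatic. In particular, the fundamental group of every compact locally CAT(0) triangle-square complex is biautomatic.
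\item[(B)] There is a compact locally CAT(0) Euclidean polyhedral complex $K$ of dimension $2$ such that $\pi_1(K)$ is not automatic.
\end{itemize}}

For (A) we leave the $1$-skeleton and use paths that travel in finitely many directions, turning only from an ``odd'' direction to a neighbouring ``even'' one. The model is given by the automatic structures on $\ZZ^2$ described by Neumann and Shapiro \cite{NS}, and by Noskov's combings of buildings \cite{Nos}. Finite families of directions in $2$-complexes were used by Ballmann and Brin \cite{BB}. Straight lines in these directions may cross an edge at infinitely many places, so an automaton cannot follow them. We therefore bend the lines slightly, making their transverse measures rational while keeping them exactly invariant.

For (B) we show that a flat containing the same patches in many orientations, at all scales, rules out automaticity. Irrational rotations are also behind \cite{LMi}, where they enter through commensurators. We are not aware of an earlier CAT(0) group, of any dimension, that has been proved not to be automatic. Our flat is a relative of the pinwheel tiling of Conway and Radin \cite{Rad}. Storing information along edges of supertiles is an idea from the theory of matching rules \cite{GoS}, and turning deterministic tilings into nonpositively curved complexes goes back to Wise \cite{Wise} and to Kari and Papasoglu \cite{KP}.

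Section \ref{prelim} collects the facts that we quote. Part (A) is proved in section \ref{rational}. Section \ref{flats} contains the obstruction to automaticity and section \ref{example} the construction of $K$; these two sections do not depend on section \ref{rational}. Section \ref{final} lists consequences and an open problem.

\section{Preliminaries}\label{prelim}

\subsection{Geometry of complexes}

A \emph{complex} is a connected, locally finite Euclidean polyhedral complex of dimension at most $2$. Its $2$-cells are convex polygons, and faces of a single cell may be identified. An action is \emph{geometric} if it is isometric, proper and cocompact. The \emph{link} $\Lk(z,X)$ of a point $z$ is the metric graph of directions at $z$, and $\angle$ denotes the distance in it, which may exceed $\pi$. A \emph{flat} is a convex subcomplex isometric to $\RR^2$.

\begin{fact}[{\cite[Chapters II.2, II.4, II.5]{BH}}]\label{link}
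A complex $X$ with finitely many shapes of cells is locally CAT(0) if and only if every injective loop in every link has length at least $2\pi$. In that case its universal cover $\widetilde X$ is CAT(0), closed cells embed in $\widetilde X$, and every local isometry $\RR^2\to X$ lifts to an isometric embedding. The nearest point projection of $\widetilde X$ onto a flat is $1$-Lipschitz.
\end{fact}

\begin{fact}[Gauss--Bonnet inequality]\label{GB}
Let $Y$ be a simply connected combinatorial $2$-complex with positive angles assigned to its corners. Suppose that the angles of every $m$-gon add up to $(m-2)\pi$, and that injective loops in links have length at least $2\pi$. For a vertex $z$ of a simple closed edge path, let $\angle_z$ be the distance in the link between the two edges of the path at $z$. Then $\sum_z(\pi-\angle_z)\geqslant 2\pi$.
\end{fact}

Indeed, the path bounds a reduced disc diagram. Its angle sum is at least $2\pi$ at each interior vertex and at least $\angle_z$ at a boundary vertex $z$, so the combinatorial Gauss--Bonnet formula gives the claim. See \cite{MW} for both ingredients.

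\subsection{Automaticity and biautomaticity}

For a word $w$, let $w(t)$ be the group element given by its first $t$ letters, or by all of $w$ if $t$ exceeds its length. A group $G$ is \emph{automatic} if there are a regular language $L$ over a finite generating set, representing all elements of $G$, and a constant $C$ with the following property: if $w,w'\in L$ represent elements at distance $\ell$, then $w(t)$ and $w'(t)$ are at distance at most $C(\ell+1)$ for all $t$. It is \emph{biautomatic} if $L$ can be chosen so that the same holds for paths whose starting points are also allowed to be $\ell$ apart.

\begin{fact}[{\cite[Lemma 2.3.9]{ECH}}]\label{length}
In an automatic structure, every $g\in G$ has a representative in $L$ whose length is bounded by a linear function of the word length of $g$.
\end{fact}

Let $G$ act on a graph $\Gamma$. A set of edge paths in $\Gamma$ is \emph{regular} if there are a directed $G$-graph $M$, invariant sets of initial and final vertices in $M$, and a finite-to-one equivariant graph map $M\to\Gamma$, such that the set consists of the images of directed paths from initial to final vertices.

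\begin{thm}[{\'Swi\k{a}tkowski \cite{Sw}}]\label{swiat}
Let $G$ act geometrically on a connected graph $\Gamma$ and let $v_0$ be a vertex. Let $\mathcal P$ be a regular set of paths with endpoints in $Gv_0$ that joins every ordered pair of points of $Gv_0$. Suppose that, for some $C$ and all $\ell$, any two paths from $\mathcal P$ whose starting points and whose ending points are at most $\ell$ apart are at most $C(\ell+1)$ apart at all times. Then $G$ is biautomatic.
\end{thm}

\section{Complexes with rational angles}\label{rational}

In this section $G$ acts on a complex $X$ as in part (A). We may assume that $X$ is not a point and that every edge lies in a $2$-cell; otherwise we attach a rectangle $e\times[0,1]$ to each edge $e$ that does not. Choose $N\geqslant2$ such that all angles are multiples of $\pi/N$, and put
\[
\delta=\frac{\pi}{2N},\qquad u_s=(\cos s\delta,\sin s\delta).
\]
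Indices are taken modulo $4N$. The letters $k,l$ denote integers and $j$ denotes an element of $\frac12+\ZZ$.

\subsection{Charts}

We fix $\eta>0$, small enough in terms of $N$ for the statements below.

\begin{df}[chart]
A \emph{chart} is a convex polygon or sector $\Omega\subseteq\RR^2$, with angles in $[\delta/2,\pi-\delta/2]$, together with piecewise linear functions $p_j\colon\Omega\to\RR$ such that:
\begin{itemize}
\item $p_{j+2N}=-p_j$, and $p_j-\langle u_j,\cdot\rangle$ is $\eta$-Lipschitz;
\item on each side of $\Omega$ one of the functions $f_k=p_{k+1/2}-p_{k-1/2}$ is constant.
\end{itemize}
We put $d_\Omega(a,b)=\max_j\,(p_j(b)-p_j(a))$. This is a metric, bi-Lipschitz to the Euclidean one.
\end{df}

Extend the $p_j$ to $\RR^2$, keeping the first condition. Then $f_k$ differs from the linear function $2\sin(\delta/2)\langle u_{k+N},\cdot\rangle$ by a $2\eta$-Lipschitz function. For small $\eta$ this has the following consequences.
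\begin{itemize}
\item[(C1)] The function $f_k$ is strictly monotone in every direction at angle at least $\delta/10$ from $\pm u_k$. Its level sets are curves whose chords are within $\delta/10$ of the direction $u_k$. With this orientation we call them \emph{$k$-leaves}, and we call their compact subarcs \emph{$k$-segments}.
\item[(C2)] The map $(f_k,f_{k+1})$ is a bi-Lipschitz homeomorphism of $\RR^2$.
\item[(C3)] Along a nontrivial $k$-segment, $p_{k-1/2}$ and $p_{k+1/2}$ increase by the same amount, called the \emph{length} of the segment. Every other $p_j$ increases by strictly less. The increment of $f_l$ has the sign of $\sin((k-l)\delta)$.
\end{itemize}
By (C1) and the bound on the angles, $\Omega$ is the set defined by inequalities $f_l\geqslant\text{const}$, one for each side. To see this, compare a point of $\Omega$ with the nearest point of a given side, and a point outside $\Omega$ with the nearest point of $\Omega$. A $k$-segment is \emph{odd} or \emph{even} according to the parity of $k$.

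\begin{lm}[paths in a chart]\label{chart}
\leavevmode
\begin{itemize}
\item[(i)] Any $a,b\in\Omega$ are joined in $\Omega$ by an odd segment followed by an even segment, with consecutive indices and of total length $d_\Omega(a,b)$. Either segment may be trivial.
\item[(ii)] Suppose that $a$ is joined to $b$ in $\Omega$ by a nontrivial $k$-segment followed by a nontrivial $l$-segment, where $l\neq k$. If $l=k\pm1$, the segments can be \emph{swapped}: $a$ is also joined to $b$ in $\Omega$ by a nontrivial $l$-segment followed by a nontrivial $k$-segment, of the same total length. Otherwise the total length exceeds $d_\Omega(a,b)$.
\end{itemize}
\end{lm}

\begin{proof}
The $4N$ half-leaves issuing from $a$ cut the plane into regions, and the region between the $k$-th and the $(k+1)$-st of them is a quadrant in the coordinates $(f_k,f_{k+1})$. If $b$ lies in it, we can reach $b$ along the sides of a coordinate rectangle in either order. By (C3), every $f_l$ is monotone along both paths, so they stay in $\Omega$. Both have length $p_{k+1/2}(b)-p_{k+1/2}(a)$, and no $p_j$ increases by more. If $l\neq k,k\pm1$, then no $j$ is adjacent to both $k$ and $l$, and (C3) gives the last claim.
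\end{proof}

Place each $2$-cell of $X$ in the plane with its sides parallel to vectors $u_k$ with $k$ even. Another such placement only permutes the indices, preserving parity.

\begin{lm}[rational charts]\label{ratchart}
The $2$-cells of $X$ can be made into charts, $G$-invariantly up to additive constants, so that:
\begin{itemize}
\item[(i)] $p_j$ is affine on each oriented edge $e$, and its increment along $e$ is a rational number depending only on $e$ and on the angle between $e$ and $u_j$;
\item[(ii)] each $2$-cell has a triangulation on whose triangles all $p_j$ are affine and at whose vertices they are rational, when normalized to vanish at a corner of the cell.
\end{itemize}
\end{lm}

\begin{proof}
Introduce unknowns $\xi(e,\theta)$, where $e$ is an unoriented edge and $\theta\in\{\frac\delta2,\frac{3\delta}2,\dots,\pi-\frac\delta2\}$. Impose the equations
\[
\xi(ge,\theta)=\xi(e,\theta),\qquad \xi(e,\pi-\theta)=-\xi(e,\theta),\qquad \sum_{e\subset\partial P}\xi\bigl(e,\angle(e,u_j)\bigr)=0
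\]
for all $g\in G$, all $2$-cells $P$ with cyclically oriented sides, and all $j$. By cocompactness this is a finite homogeneous linear system with integer coefficients. It has the solution $|e|\cos\theta$, so it has rational solutions arbitrarily close to that one. Take such a solution.

Define $p_j$ on $\partial P$ by the increments $\xi(e,\angle(e,u_j))$. At the barycentre of the vertices of $P$ give it the mean of its values at the vertices, and extend it affinely over the triangles joining the barycentre to the sides. The solution $|e|\cos\theta$ would give $\langle u_j,\cdot\rangle$ up to a constant, so a close enough solution satisfies the Lipschitz condition. Finally, $u_{k-1/2}$ and $u_{k+1/2}$ make the same angle with a side parallel to $u_k$, so $f_k$ is constant on that side.
\end{proof}

By (i), when two $2$-cells are laid out on opposite sides of a common edge, their functions $p_j$ agree along it up to additive constants.

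\subsection{Normal paths}

A \emph{leaf path} is a finite concatenation of segments in $2$-cells of $X$. Let $d(x,y)$ be the infimum of the lengths of leaf paths from $x$ to $y$. This is a $G$-invariant metric, bi-Lipschitz to the CAT(0) metric. The infimum is attained. Indeed, by Lemma \ref{chart}(i) it equals the infimum of $\sum d_{P_i}(z_i,z_{i+1})$ over chains with $z_i,z_{i+1}\in P_i$. By the triangle inequality we may assume that no cell $P_i$ repeats, and then local finiteness and compactness apply. In the rest of this section a \emph{geodesic} is a shortest leaf path.

The \emph{direction} of a $k$-segment issuing from $z$ is the point $u_k\in\Lk(z,X)$, rather than its actual tangent. Each such point of the link is the direction of exactly one germ of a segment. We put $\pa(u_k)=1$ for odd $k$ and $\pa(u_k)=0$ for even $k$. The distance between two directions, if finite, is a multiple of $\delta$, and it is an odd multiple exactly when their parities differ.

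\begin{df}[normal path]
A leaf path is \emph{normal} if at each interior point its backward direction $u$ and its forward direction $w$ satisfy
\begin{equation}\label{normal}
\angle(u,w)\geqslant\pi+\delta\,\bigl(\pa(w)-\pa(u)\bigr).
\end{equation}
\end{df}

Links of points other than vertices have diameter at most $\pi$. At such a point a normal path either goes \emph{straight}, with angle $\pi$, or has a \emph{break}, where it changes from odd to even with angle $\pi-\delta$. Hence:
\begin{itemize}
\item[(N)] a normal path with no vertex of $X$ in its interior consists of a straight odd part followed by a straight even part, either of which may be trivial.
\end{itemize}
The path given by Lemma \ref{chart}(i) in a $2$-cell is normal, because arcs of length at most $\pi$ in a link are shortest.

\begin{lm}[uniqueness]\label{unique}
Normal paths are injective, and two normal paths from $x$ to $y$ coincide.
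\end{lm}

\begin{proof}
Given one or two normal paths, subdivide $X$ by cutting each $2$-cell along the finitely many leaves that carry their segments. Measure the corners of the pieces by the angles between directions. The links are then those of $X$. Along the boundary of a piece, the actual tangent is always within $\delta/10$ of the assigned direction. The assigned exterior angles therefore add up to $2\pi$, as the actual ones do, and Fact \ref{GB} applies.

Along a normal path with first direction $w$, the inequalities \eqref{normal} telescope and give
\[
\sum_{z\text{ interior}}(\pi-\angle_z)\leqslant\delta\pa(w).
\]
For a simple closed normal path the sum in Fact \ref{GB} would thus be at most $\pi+\delta$. So normal paths are injective.

Two different normal paths from $x$ to $y$ contain subpaths with the same start, the same end and disjoint interiors. Their first directions $w_1,w_2$ are distinct, so $\angle(w_1,w_2)\geqslant\delta(\pa(w_1)+\pa(w_2))$. Hence the common start and the interior points together contribute at most $\pi$ to the sum in Fact \ref{GB}. The common end contributes less than $\pi$, a contradiction.
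\end{proof}

It follows that a normal path meets each closed $2$-cell in a connected set, consisting of at most two segments.

\begin{lm}[shortcuts]\label{short}
At each interior point $z$ of a geodesic we have $\angle(u,w)\geqslant\pi-\delta$. If equality holds, short pieces of the geodesic before and after $z$ can be swapped, giving another geodesic. In particular, a geodesic can violate \eqref{normal} only by changing from even to odd with angle $\pi-\delta$.
\end{lm}

\begin{proof}
A geodesic does not backtrack, so suppose that $0<\angle(u,w)<\pi$. Lay out in the plane the cells met by the shortest arc from $u$ to $w$ in the link. Their functions $p_j$, normalized to vanish at $z$, fit together and are positively homogeneous near $z$. They make the sector between the two halves of the path into a chart. In this chart the path is a $k$-segment followed by an $l$-segment, with $|k-l|\delta=\pi-\angle(u,w)$. Now apply Lemma \ref{chart} to points close to $z$. The last claim follows by parity.
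\end{proof}

\begin{lm}[existence]\label{exist}
Any $x,y\in X$ are joined by a normal path $\gamma_{xy}$, and this path is a geodesic.
\end{lm}

\begin{proof}
Call a direction at $z\neq y$ \emph{descending} if some geodesic from $z$ to $y$ starts in it. Put $z_0=x$. If $z_i\neq y$, choose a descending direction at $z_i$, odd if possible, and a $2$-cell $P_i$ containing it. Follow the corresponding leaf in $P_i$ for as long as the path remains an initial part of a geodesic to $y$. Call the endpoint $z_{i+1}$.

Suppose that \eqref{normal} fails at $z_{i+1}$. By Lemma \ref{short}, the segment $z_iz_{i+1}$ is even, and a swap at $z_{i+1}$ shows that some interior point $a$ of this segment has an odd descending direction. Since $a$ is not a vertex, Lemma \ref{short} also shows that this direction makes the angle $\pi-\delta$ with the backward direction. So the segment $z_ia$ and a short segment in this direction lie in one $2$-cell and have consecutive indices. Swapping them gives an odd descending direction at $z_i$, contrary to our choice.

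Thus every initial part of our path is normal and geodesic. No cell occurs three times among the $P_i$. Otherwise the path between the first and the third occurrence would lie in that cell, and by maximality of the steps it would have two breaks there. Only finitely many cells lie within distance $d(x,y)$ of $x$, so the process reaches $y$.
\end{proof}

We parametrize $\gamma_{xy}$ by length and keep it constant after it reaches $y$. Cut $\gamma_{xy}$ at its endpoints, at its breaks and wherever it passes from one open cell to another. Its \emph{pattern} is the sequence of open cells containing the cutting points and the open segments between them, together with the directions of these segments. Only finitely many patterns occur when $x$ and $y$ range over a bounded set.

\begin{lm}[continuity]\label{cont}
The path $\gamma_{xy}$ depends continuously on $(x,y)$ in the uniform metric.
\end{lm}

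\begin{proof}
Let $(x_n,y_n)\to(x,y)$ and $\gamma_n=\gamma_{x_ny_n}$. After passing to a subsequence, the $\gamma_n$ have the same pattern and their cutting points converge. Then $\gamma_n$ converges uniformly to a geodesic $\gamma$ from $x$ to $y$. By Lemma \ref{unique} it suffices to show that $\gamma$ is normal.

If it is not, then at some point $z$ it changes from an even segment to an odd one with angle $\pi-\delta$. These two segments are limits of segments of $\gamma_n$, joined by a subpath that shrinks to $z$. By (N) this subpath contains a vertex of $X$. So $z$ is a vertex, and for large $n$ it is the only vertex on the subpath. By (N) again, $\gamma_n$ is straight from the even segment to $z$, and from $z$ to the odd segment. A straight path issuing from a vertex stays in one cell for a definite time. Hence for large $n$ the directions of $\gamma_n$ at $z$ are those of $\gamma$, which contradicts the normality of $\gamma_n$.
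\end{proof}

\begin{prop}[fellow traveling]\label{ftp}
There is a constant $C$ such that for all $x,y,x',y'\in X$ and all $t$,
\[
d\bigl(\gamma_{xy}(t),\gamma_{x'y'}(t)\bigr)\leqslant C\bigl(d(x,x')+d(y,y')\bigr).
\]
\end{prop}

\begin{proof}
Put $\ell=d(x,x')+d(y,y')$. Implied constants below depend only on the charts. Normal paths are geodesics, so $d$ agrees with $d_P$ on each $2$-cell $P$.

Assume first that the two paths have the same pattern. We show that they are at Hausdorff distance $O(\ell)$. They visit the same vertices of $X$, so after cutting at these we may assume that both are as in (N). Their odd parts cross the same cells in the same directions. In each of these cells, consider the difference between the values of $f_k$ on the two odd $k$-segments. By Lemma \ref{ratchart}(i), its absolute value does not change when the paths cross an edge. It therefore equals its value in the first cell, which is $O(d(x,x'))$. In the same way, the differences for the even parts are $O(d(y,y'))$.

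Two corresponding cutting points are either endpoints, or points of one edge transverse to the leaves, or breaks in one open $2$-cell. They are $O(\ell)$ apart, by (C1) in the second case and by (C2) in the third. By (C2), corresponding segments are then at Hausdorff distance $O(\ell)$. Since both paths are geodesics parametrized by length, they are $O(\ell)$ apart at all times.

In general, move $x$ to $x'$ and $y$ to $y'$ along geodesics at constant speed, with parameter $s\in[0,1]$. The resulting normal path depends continuously on $s$ by Lemma \ref{cont}. The interval is the union of finitely many sets on which the pattern is constant, and on each of them the dependence is $O(\ell)$-Lipschitz. The same bound holds on their closures. A map that is Lipschitz with a given constant on each member of a finite closed cover of an interval is Lipschitz with that constant on the whole interval.
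\end{proof}

\begin{proof}[Proof of part (A) of the Main Theorem]
Let $q$ be a common denominator of the numbers $\xi(e,\theta)$. In each $2$-cell normalize the $p_j$ to vanish at a corner, and draw all $k$-leaves on which $f_k\in\frac1q\ZZ$, for all $k$. This does not depend on the corner, and it includes the sides of the cell. The union of these leaves, with vertices at their intersection points, is a connected graph $\Gamma$ on which $G$ acts geometrically.

In a triangle from Lemma \ref{ratchart}(ii), a vertex of $\Gamma$ is the unique solution of linear equations that have rational coefficients in barycentric coordinates. So all $p_j$ are rational at the vertices of $\Gamma$, and the edges of $\Gamma$ have rational lengths. We subdivide them so that all have the same length.

Let $v_0$ be a vertex of $X$ and let $\mathcal P$ be the set of normal paths with endpoints in $Gv_0$. Consider the part of such a path between two consecutive vertices of $X$. By (N), its odd part starts at a vertex and its even part ends at a vertex. The condition $f_k\in\frac1q\ZZ$ is preserved when a straight path crosses an edge. So $\mathcal P$ consists of edge paths in $\Gamma$.

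An edge path in $\Gamma$ is normal if and only if each pair of consecutive edges satisfies \eqref{normal}. Let the vertices of $M$ be the points of $Gv_0$ and the oriented edges of $\Gamma$, each edge lying over its terminal vertex. Draw an arrow from each $v\in Gv_0$ to every edge starting at $v$, and from $e$ to $e'$ whenever $ee'$ is normal. The initial vertices are the points of $Gv_0$, and the final vertices are all those lying over $Gv_0$. This shows that $\mathcal P$ is regular.

The inclusion $\Gamma\to X$ is a quasi-isometry. Lemma \ref{exist} and Proposition \ref{ftp} therefore give the remaining hypotheses of Theorem \ref{swiat}.
\end{proof}

\section{Flats and automaticity}\label{flats}

\begin{df}[pinwheel flat]\label{pin}
Let $G$ act geometrically and cellularly on a CAT(0) complex $X$. A flat $F\subseteq X$ is a \emph{pinwheel flat} if there is an irrational multiple $\omega$ of $\pi$ with the following property. For every $m$ there is $\kappa>0$ such that every disc in $F$ of sufficiently large radius $r$ contains discs $B_0,\dots,B_m$ of radius $\kappa r$, and there are $g_0,\dots,g_m\in G$ such that $g_j$ maps $B_j$ onto $B_0$ by an orientation-preserving isometry with rotation angle $-j\omega$.
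\end{df}

\begin{thm}\label{obstruction}
If $X$ contains a pinwheel flat, then $G$ is not automatic.
\end{thm}

\begin{proof}
Suppose that $L$ is an automatic structure on $G$, accepted by a deterministic automaton with set of states $Q$. Identify $F$ with $\RR^2$ and let $o$ be the origin. Let $\rho\colon X\to F$ be the nearest point projection. An open $2$-cell of $F$ is open in $X$, so each of its points is its own only preimage under $\rho$. By density it follows that
\begin{equation}\label{cover}
\text{if $Y\subseteq X$ is compact and $\rho(Y)$ contains an open set $V\subseteq F$, then $V\subseteq Y$.}
\end{equation}

\emph{Step 1: a family of almost parallel words.}
For a large integer $R$, choose words $w_0,\dots,w_{4R}=w_0$ in $L$ such that $w_io$ is within a bounded distance of the $i$-th integer point on the boundary of $[0,R]^2$. By Fact \ref{length} we may assume that their lengths are at most $\lambda R$, for a fixed integer $\lambda$. By fellow traveling, $\Phi_R(i,t)=w_i(t)o$ is Lipschitz on the integer points of $[0,4R]\times[0,\lambda R]$. Extend it along geodesics over the unit edges, and by coning over the unit squares. The resulting map $\Phi_R$ has a Lipschitz constant independent of $R$.

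The boundary loop of $\rho\Phi_R$ winds once around every point of $[0,R]^2$ that is not within a bounded distance of the boundary of this square. By \eqref{cover}, these points lie in the image of $\Phi_R$. Along a subsequence, the maps
\[
u\mapsto R^{-1}\rho\Phi_R(Ru)\qquad\text{and}\qquad u\mapsto R^{-1}\operatorname{dist}(\Phi_R(Ru),F)
\]
converge uniformly on $[0,4]\times[0,\lambda]$ to Lipschitz maps $\varphi$ and $\psi$, and $\varphi(\psi^{-1}(0))$ contains $[0,1]^2$. By Rademacher's theorem and the area formula, there is an interior point $u_0\in\psi^{-1}(0)$ at which both maps are differentiable and the derivative $D$ of $\varphi$ is invertible. The derivative of $\psi$ vanishes at $u_0$, since $\psi\geqslant0$.

Consequently, for every $\varepsilon>0$ and for arbitrarily large $r$, there are a number $R$, a disc $U$ of radius $r$ in the domain of $\Phi_R$, and an affine map $\Lambda\colon\RR^2\to F$ with linear part $D$, such that
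\begin{equation}\label{affine}
\operatorname{dist}(\Phi_R(u),\Lambda(u))\leqslant\varepsilon r\qquad\text{for all }u\in U.
\end{equation}
All constants below are independent of $\varepsilon$ and $r$. We take $\varepsilon$ small and then $r$ large. Let $U'$ be the disc concentric with $U$ of radius $r/2$. By \eqref{affine}, the winding number argument and \eqref{cover} give $\Lambda(U')\subseteq\Phi_R(U)$.

\emph{Step 2: many directions in one disc.}
Choose $C_0$ such that $\Phi_R$ maps unit squares to sets of diameter at most $C_0$. Let $m$ be $|Q|$ times the maximal number of elements $g\in G$ with $go$ in a ball of radius $C_0$. Apply Definition \ref{pin} inside $\Lambda(U')$. We obtain discs $B_0,\dots,B_m$, whose radius is a fixed multiple of $r$, and elements $g_0,\dots,g_m$.

A \emph{$j$-track} is a path $t\mapsto g_jw_i(t)$ in $G$, where the line $\{i\}\times\RR$ meets $U$. Its \emph{state} at time $t$ is the state of the automaton after reading $t$ letters of $w_i$. For each $j$ there are at most $2r+1$ such tracks. While $\Lambda(i,t)\in B_j$, the point $g_jw_i(t)o$ is within $\varepsilon r$ of $g_j\Lambda(i,t)$. The latter point moves in $B_0$ with constant velocity $v_j$, the rotation of $D(0,1)$ by $-j\omega$. The vectors $v_j$ are nonzero and pairwise distinct. In particular, the word $w_i$ cannot end while this point is in the disc concentric with $B_0$ of half the radius. We only use tracks at such times.

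Let $B$ be the disc concentric with $B_0$ of one tenth of its radius. For every $z\in B\cap\ZZ^2$ and every $j$, some $j$-track passes within $C_0$ of $z$, because $B_j\subseteq\Phi_R(U)$. By the choice of $m$, two of these $m+1$ tracks pass through the same element of $G$ in the same state. Fix one such coincidence for each $z$. For some pair $a\neq b$, at least $c_1r^2$ of the points $z$ have a coincidence between an $a$-track and a $b$-track, where $c_1>0$ is a constant. Call these coincidences \emph{crossings}.

\emph{Step 3: a parallelogram.}
A given track at a given time takes part in at most $C_1$ crossings, for a constant $C_1$. Choose $\tau>0$ such that $2(2r+1)\,C_1(\tau r+1)<c_1r^2$ for large $r$. The left side bounds the number of crossings for which one of the two tracks has no further crossing at least $\tau r$ steps later. Hence there is a crossing, near a point $z$, of an $a$-track $\alpha$ and a $b$-track $\beta$ such that:
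\begin{itemize}
\item $s\geqslant\tau r$ steps later, $\alpha$ crosses a $b$-track $\beta'$;
\item $s'\geqslant\tau r$ steps later, $\beta$ crosses an $a$-track $\alpha'$.
\end{itemize}
These two crossings are within $O(\varepsilon r)$ of $z+sv_a$ and $z+s'v_b$. So the parallelogram with vertices $z$, $z+sv_a$, $z+s'v_b$ and $z+sv_a+s'v_b$ lies in the part of $B_0$ where we may use the tracks.

Let $w$ be the word read along $\alpha$ up to the crossing near $z$. Let $W_1$ be $w$ followed by the next $s$ letters of $\alpha$ and then by $s'$ letters of $\beta'$. Let $W_2$ be $w$ followed by the next $s'$ letters of $\beta$ and then by $s$ letters of $\alpha'$. Since states agree at crossings, $W_1$ and $W_2$ are prefixes of words of $L$. Each can be completed to a word of $L$ by at most $|Q|$ letters.

Read from $g_a$, both completed words end within $O(\varepsilon r)$ of $z+sv_a+s'v_b$. By fellow traveling they are $O(\varepsilon r)$ apart at all times. However, $\min(s,s')$ steps after the end of $w$ they are at least $\tau r|v_a-v_b|-O(\varepsilon r)$ apart. For small $\varepsilon$ this is a contradiction.
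\end{proof}

\section{The example}\label{example}

We construct a hierarchical tiling of the plane, thicken its edges, and label the resulting cells with finitely many labels. The complex $K$ is obtained by identifying cells with equal labels.

\subsection{A substitution}

Put $h=\sqrt5$, and in this subsection write $(x,y)$ for the point $(x,yh)$. The \emph{prototiles} are:
\begin{itemize}
\item the triangle $A$ with vertices $(0,0),(3,0),(1,1)$, which has sides $3,3,\sqrt6$;
\item the triangle $I$ with vertices $(0,0),(2,0),(1,1)$, which has sides $\sqrt6,\sqrt6,2$;
\item for $a=1,2$, the rectangle $R_a$ with horizontal side $a$ and vertical side $h$;
\item for $a=1,2$, the right triangle $\Delta_a$ with horizontal leg $a$ and vertical leg $h$, and its mirror image, which we count as a separate prototile but also denote by $\Delta_a$.
\end{itemize}
The triangles $A$ and $I$ are acute, so every prototile $t$ contains its circumcentre $c(t)$. The angle $\omega$ between the equal sides of $A$ has $\cos\omega=2/3$. It is an irrational multiple of $\pi$, because $2\cos\omega$ is not an algebraic integer.

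Fix a large integer $n$. The \emph{standard subdivision} of the dilated tile $nt$ is the usual one into $n^2$ copies of $t$ if $t$ is $A$, $I$ or $R_a$. For $t=\Delta_a$ it consists of $n$ translates of $t$ along the hypotenuse and a staircase of translates of $R_a$. A \emph{splitting cell} is a copy of $R_2$ cut into one $I$ and two copies of $\Delta_1$, so that one of its horizontal sides is divided in half.

We define a tiling $\sigma(t)$ of $nt$. For $t=\Delta_a$ it is the standard subdivision. In the other cases we change the standard subdivision in one place, far from the boundary, using local coordinates.
\begin{itemize}
\item For $t=A$, take the hexagon formed by the six tiles around $(3,0)$. Cut its upper half, the trapezoid $(0,0),(6,0),(4,1),(1,1)$, along the broken line through $(1,1),(2,0),(4,1),(4,0)$. The pieces are $I$, a copy of $A$ rotated by $\omega$, and two copies of $\Delta_2$. Cut the lower half symmetrically with respect to the point $(3,0)$.
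\item For $t=I$, replace two tiles sharing a side of length $2$ by four copies of $\Delta_1$.
\item For $t=R_2$, replace two tiles sharing a side of length $2$ by two splitting cells, dividing the shared side.
\item For $t=R_1$, take the block $[0,3]\times[-2,2]$. Cut $[0,3]\times[0,1]$ into $A$, $\Delta_1$ and $\Delta_2$ along the broken line through $(0,0),(1,1),(3,0)$. Fill $[0,3]\times[1,2]$ with the tile $[0,1]\times[1,2]$ and a splitting cell whose upper side is divided. Tile the lower half by reflection in the horizontal axis.
\end{itemize}
Identify each tile of $\sigma(t)$ with a prototile by an orientation-preserving isometry, using a translation whenever possible. Also fix an orientation of each interior edge of $\sigma(t)$. The following properties are read off from the construction.
\begin{itemize}
\item[(S1)] The tiling $\sigma(t)$ is edge-to-edge and cuts each side of $nt$ into $n$ equal edges. Each corner of $nt$ lies in a single tile, and the vector from the corner to the circumcentre of this tile is the same as in $t$.
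\item[(S2)] The tiles with an edge on a given side of $nt$ are translates of $t$, with one exception: along a leg of $n\Delta_a$, all but the tile at the acute corner are translates of $R_a$. In all cases their circumcentres are as far from this side as $c(t)$ is from the corresponding side of $t$.
\item[(S3)] No two tiles share a hypotenuse. Hence adjacent tiles have distinct circumcentres.
\item[(S4)] Every prototile produces a copy of $A$ within four substitutions, as the chains $\Delta_2\to R_2\to\Delta_1\to R_1\to A$ and $I\to\Delta_1$ show. The tiling $\sigma(A)$ contains, away from its boundary, both a translate of $A$ and a copy of $A$ rotated by $\omega$.
\end{itemize}

Iterating $\sigma$ around an interior translate of $A$ gives edge-to-edge tilings $\TT_0,\TT_1,\dots$ of the plane. The tiles of $\TT_k$ are called \emph{$k$-supertiles}. They are prototiles dilated by $n^k$, and each $(k+1)$-supertile is divided into its \emph{children} according to $\sigma$. Every bounded set lies in the interior of some supertile.

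\begin{df}[seams and types]
A \emph{seam} is an edge of some $\TT_k$ that is not contained in the boundary of a $(k+1)$-supertile. It inherits an orientation from $\sigma$, and so it has a left and a right \emph{bank}. Every edge $f$ of every $\TT_j$ lies in a unique seam. We say that $f$ \emph{ends} at its endpoint $v$ if $v$ is an endpoint of this seam, and that $f$ \emph{passes} $v$ otherwise.

The \emph{type} of a supertile is its prototile, together with the information whether each side ends at or passes each of its endpoints. The \emph{name} $\mu(E)$ of a seam $E$ consists of the type of the supertile in whose subdivision $E$ is an interior edge, and of the corresponding edge of $\sigma(t)$.
\end{df}

A side of a child passes its endpoint $v$ exactly when it lies in a side of the parent, and either $v$ is not a corner of the parent or that side of the parent passes $v$. So the type of a supertile determines the types of its children. In particular, $\mu(E)$ determines the types of the two supertiles that have $E$ as a side. Seams do not cross, so at most one side of a supertile passes a given corner.

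\begin{lm}[crossing a seam]\label{across}
Let $S,S'$ be $j$-supertiles with a common side $f$, contained in the seam $E$. Then $\mu(E)$, the bank on which $S$ lies, and the type of $S$ with the side $f$ marked determine the type of $S'$ with the side $f$ marked.
\end{lm}

\begin{proof}
Define the \emph{position} of $f$ to be the following data: which endpoints of $E$ lie in $f$, and, if $f\neq E$, whether $f$ is the first, the last or neither of the $n$ edges in the side of the parent containing it. This is the same for $S$ and $S'$. It suffices to show that, given $\mu(E)$ and the bank, the position and the marked type of $S$ determine each other.

The side $f$ ends precisely at the endpoints of $E$ that it contains. So the marked type shows which these are, and in particular whether $f=E$. If $f=E$, the marked type is determined by $\mu(E)$.

Let $f\neq E$, and let $S_0\supset S$ be the supertile that has $E$ as a side. By (S2), $S$ is homothetic to $S_0$, unless $E$ is a leg of a right triangle $S_0$ and $f$ does not contain its acute corner; in that case $S$ is the corresponding rectangle. Let $g$ be the other side of $S$ at the initial endpoint $v$ of $f$. Then $g$ passes $v$ if and only if $v$ is an endpoint of $E$ and the corresponding side of $S_0$ passes $v$. Moreover, $g$ passes its other endpoint if and only if it lies in the boundary of the parent, that is, if and only if $f$ is the first edge. The terminal endpoint of $f$ is treated in the same way. Finally, a side of $S$ disjoint from $f$ is interior to the parent and ends at both endpoints. These rules give the marked type in terms of the position, and they recover the position from the marked type.
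\end{proof}

\subsection{The flat $F$ and the complex $K$}

For a tile $T$ of $\TT_0$ and a vertex $v$ of $T$, put $v_T=\frac12(v+c(T))$. Consider the following polygons.
\begin{itemize}
\item The \emph{core} of a tile $T$ has vertices $v_T$, for all vertices $v$ of $T$.
\item The \emph{band} of an edge $e=vv'$ between tiles $T$ and $T'$ is the rectangle $v_Tv'_Tv'_{T'}v_{T'}$. Its side $v_Tv_{T'}$ is the \emph{rung} of $e$ at $v$.
\item The \emph{junction} of a vertex $v$ has vertices $v_T$, for all $T\ni v$. If $T$ has angle $\theta$ at $v$, then the junction has angle $\pi-\theta$ at $v_T$.
\end{itemize}
These polygons tile the plane, as one sees by dropping perpendiculars from the vertices of each core to the sides of its tile. By (S2) and (S3), all rungs across a seam $E$ have the same positive length, determined by $\mu(E)$.

Let $v$ be a vertex of $\TT_k$ but not of $\TT_{k+1}$. By (S1), the tiles of $\TT_0$ at $v$ correspond to the $k$-supertiles at $v$, and the vectors from $v$ to their circumcentres agree up to the factor $n^k$. There are two cases.

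If $v$ is interior to a $(k+1)$-supertile $S$, then all edges end at $v$. The junction is determined by the vertex of $\sigma(t)$ corresponding to $v$, and we call it \emph{full}.

Otherwise $v$ is interior to a common side of two $(k+1)$-supertiles $S,S'$, and exactly two edges pass $v$. By (S2) their rungs are opposite sides of a rectangle, the \emph{bridge} at $v$. Its other two sides are called \emph{bases}. If three tiles of $S$ meet at $v$, then the part of the junction beyond the base on the bank of $S$ is a triangle, called a \emph{cap}. If only two tiles of $S$ meet at $v$, then both have a right angle there, there is no cap, and the base is the rung of the edge between them. The same applies to $S'$.

Let $F$ be the plane divided into cores, full junctions and caps, which we call \emph{blocks}, and into bands and bridges, which we call \emph{strip cells}.

\begin{df}[labels]
Every label records the kind of the cell, together with the following data.
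\begin{itemize}
\item The core of $T$ is labelled by the type of $T$, and a side of the core by this type with the side marked.
\item The rung of $e$ at $v$ is labelled by the name of the seam containing $e$, by whether $v$ is the initial or the terminal endpoint of $e$, and by whether $e$ ends at or passes $v$.
\item A full junction, a cap, or the base of a cap, belonging to a vertex $v$ and a $(k+1)$-supertile $S$ as above, is labelled by the type of $S$ and the vertex of $\sigma(t)$ corresponding to $v$.
\item A strip cell is labelled by the labels of its four sides, listed in their positions relative to the oriented seam.
\end{itemize}
We orient rungs from the left bank to the right bank, and the remaining edges counterclockwise around their blocks.
\end{df}

There are finitely many labels. Two $2$-cells with the same label are related by a canonical orientation-preserving isometry, which preserves the labels and orientations of their sides. Let $K$ have one edge for each edge label and one $2$-cell for each $2$-cell label, glued according to the labels, with vertices identified only as the gluing requires. This is a compact complex, and there is a surjective cellular map $F\to K$.

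\begin{lm}[corners determine cells]\label{determ}
\leavevmode
\begin{itemize}
\item[(i)] Each edge of $K$ occurs at most once in the boundaries of all blocks of $K$.
\item[(ii)] A corner of a strip cell of $K$ is determined by the two edge-ends that it joins.
\end{itemize}
\end{lm}

\begin{proof}
The label of a core side determines its core, and the label of the base of a cap determines the cap. The label of the rung of an ending edge determines a type, an edge of $\sigma(t)$ and an endpoint of that edge. It therefore determines the adjacent full junction or cap, if there is one, and the side of it. The rung of a passing edge lies in no block. This proves (i).

A corner of a band joins a rung and a core side. A corner of a bridge joins the rung of a passing edge and a base. In both cases the end of that rung tells us $\mu(E)$, the bank, and which corner of the rectangle we are at.

For a band, Lemma \ref{across} with $j=0$ gives the label of the opposite core side. The type of the tile shows where the edge ends, which gives the labels of both rungs.

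For a bridge, the label of a base, with or without a cap, determines the type of $S$ and the place of $v$ on a side of $S$, and is determined by them. Lemma \ref{across} gives the type of $S'$ with its side marked, and the place of $v$ on this side is known. This gives the label of the other base. The labels of the two remaining sides depend only on $\mu(E)$.
\end{proof}

\begin{prop}\label{npc}
The complex $K$ is locally CAT(0), and $F\to K$ is a local isometry.
\end{prop}

\begin{proof}
Every vertex of $F$ has the form $v_T$. Let $\theta$ be the angle of $T$ at $v$, and let $\chi$ record which side of $T$, if any, passes $v$: the clockwise one or the counterclockwise one. The link of $v_T$ in $F$ is a circle made of four arcs. They have lengths $\theta,\frac\pi2,\pi-\theta,\frac\pi2$ and come from the core, a band, the junction and a band. If a side of $T$ passes $v$, the third arc consists of a bridge corner of length $\frac\pi2$ and, if $\theta<\frac\pi2$, a cap corner of length $\frac\pi2-\theta$. This oriented subdivided circle depends only on $(\theta,\chi)$, and we denote it by $C(\theta,\chi)$.

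We claim that the label of an edge of $F$, with a chosen end, determines $(\theta,\chi)$ at this end and the corresponding vertex of $C(\theta,\chi)$. For a core side this information is part of the type. For the base of a cap it is read from $\sigma(t)$. For a rung, the label and the end give the name $\mu(E)$, the bank, and the side of the rung on which the band lies. If the edge ends at $v$, then $(\theta,\chi)$ is the same as for the supertile with side $E$ on that bank, whose type is given by $\mu(E)$. If the edge passes $v$, then $\chi$ is known, and $\theta$ is given by (S2). Note that along a leg of a right triangle, all angles at interior points of $E$ are right angles. This proves the claim.

Consequently, every vertex link $\mathcal L$ of $K$ has a map to one circle $C(\theta,\chi)$. This map is isometric on edges, and it sends strip corners to strip corners and block corners to block corners. For each vertex of $F$ over the given vertex of $K$, the composition $C(\theta,\chi)\to\mathcal L\to C(\theta,\chi)$ is the identity. So the links of $F$ embed isometrically in those of $K$, and $F\to K$ is a local isometry.

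Suppose that $\mathcal L$ contains an injective loop shorter than $2\pi$. Its image in $C(\theta,\chi)$ has degree zero, so it covers each edge an even number of times. The loop contains at most three strip corners, since each has length $\frac\pi2$. It contains at least one, since block corners are pairwise disjoint arcs by Lemma \ref{determ}(i). Hence it contains exactly two strip corners, and they lie over the same edge of $C(\theta,\chi)$.

A block corner in the loop would join an endpoint of one of them to an endpoint of the other. This is impossible, because no block corner of $C(\theta,\chi)$ has both endpoints on one strip corner. So the loop consists of two distinct strip corners with the same endpoints, contrary to Lemma \ref{determ}(ii). Fact \ref{link} completes the proof.
\end{proof}

\begin{proof}[Proof of part (B) of the Main Theorem]
By Proposition \ref{npc} and Fact \ref{link}, the universal cover $\widetilde K$ is CAT(0) and $F$ lifts to a flat in it. By Theorem \ref{obstruction}, it suffices to show that this is a pinwheel flat.

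Let $S,S'$ be $k$-supertiles of the same type. The canonical isometry $S\to S'$ preserves the types of all their descendants and the names of all seams in their interiors. It therefore preserves the labels of all cells of $F$ in $S$ that are farther than a fixed constant from $\partial S$. On any disc in this region it commutes with the map to $K$, so there it agrees with an element of $\pi_1(K)$.

Fix $m\geqslant1$. A disc of large radius $r$ contains a supertile whose size is at least a fixed multiple of $r$. By (S4), within four generations this supertile has a descendant with prototile $A$. Descend $m$ more generations, choosing the rotated interior copy of $A$ exactly $j$ times and the translated interior copy otherwise. For $j=0,\dots,m$ we obtain supertiles $S_j$ of the same size, where $S_j$ is rotated by $j\omega$ relative to $S_0$. They have the same type, because all their sides end at both endpoints. Their inradius is at least $2\kappa r$, where $\kappa>0$ depends only on $m$. The discs of radius $\kappa r$ about their incentres satisfy Definition \ref{pin}.
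\end{proof}

\section{Final remarks}\label{final}

Part (A) proves Conjecture 1.2 of \cite{LMc} and, as a special case, Conjecture 6.2 of \cite{Kan} that $\pi_1(X_2)$ is biautomatic. The radial and crumpled flats found in \cite{Kan} obstruct the Gersten--Short geodesics, but not the normal paths of section \ref{rational}. We make no claim about the fellow traveling of Gersten--Short geodesics in complexes without such flats, which is the subject of \cite[Conjecture 6.1]{Kan}.

Part (A) also applies to all CAT(0) $2$-complexes built from regular polygons. Together with part (B), it shows that $\pi_1(K)$ acts geometrically on a CAT(0) $2$-complex, but does not act geometrically and cellularly on any such complex with rational angles.

Irrational angles do not by themselves prevent biautomaticity, as a flat torus made from a generic parallelogram shows. This leaves the following question.

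\begin{oprob}
Let $G$ act geometrically and cellularly on a CAT(0) Euclidean $2$-complex. Suppose that there is a uniform bound on the number of directions taken by the edges of any one flat. Is $G$ biautomatic?
\end{oprob}

\begin{thebibliography}{99}
\small
\bibitem{BB} W. Ballmann, M. Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES 82 (1995).
\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{ECH} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson, W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.
\bibitem{FHT} B. Farb, C. Hruska, A. Thomas, \emph{Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices}, arXiv:0803.2484.
\bibitem{GS} S. Gersten, H. Short, \emph{Small cancellation theory and automatic groups}, Invent. Math. 102 (1990); Part II, Invent. Math. 105 (1991).
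\bibitem{GoS} C. Goodman-Strauss, \emph{Matching rules and substitution tilings}, Ann. of Math. 147 (1998).
\bibitem{HK} G. C. Hruska, B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005).
\bibitem{HV} S. Hughes, M. Valiunas, \emph{Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity}, Comment. Math. Helv. 99 (2024).
\bibitem{JS} T. Januszkiewicz, J. \'Swi\k{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. IH\'ES 104 (2006).
\bibitem{Kan} M. Kandybo, \emph{On the biautomaticity of CAT(0) triangle-square groups}, arXiv:2412.02892.
\bibitem{KP} J. Kari, P. Papasoglu, \emph{Deterministic aperiodic tile sets}, Geom. Funct. Anal. 9 (1999).
\bibitem{KTP} C. Kristof-Tessier, P. Przytycki, \emph{Biautomaticity of Coxeter blowups}, arXiv:2612.15121.
\bibitem{LMi} I. Leary, A. Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021).
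\bibitem{LMc} R. Levitt, J. McCammond, \emph{Triangles, squares and geodesics}, arXiv:0910.5688.
\bibitem{MW} J. McCammond, D. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002).
\bibitem{NS} W. Neumann, M. Shapiro, \emph{Equivalent automatic structures and their boundaries}, Internat. J. Algebra Comput. 2 (1992).
\bibitem{NR} G. Niblo, L. Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998).
\bibitem{Nos} G. Noskov, \emph{Combing Euclidean buildings}, Geom. Topol. 4 (2000).
\bibitem{OP} D. Osajda, P. Przytycki, \emph{Coxeter groups are biautomatic}, Invent. Math. (2025).
\bibitem{Oya} K. Oyakawa, \emph{7-located 5-systolic groups are biautomatic}, arXiv:2612.07284.
\bibitem{Rad} C. Radin, \emph{The pinwheel tilings of the plane}, Ann. of Math. 139 (1994).
\bibitem{Sw} J. \'Swi\k{a}tkowski, \emph{Regular path systems and (bi)automatic groups}, Geom. Dedicata 118 (2006).
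\bibitem{Wise} D. Wise, \emph{Complete square complexes}, Comment. Math. Helv. 82 (2007).
\end{thebibliography}

\end{document}
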